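\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\width}{width}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\def\HH{\mathbb H}
\def\RR{\mathbb R}
\def\BB{\mathbb B}
\def\cH{\mathcal H}
\def\cK{\mathcal K}
\def\cA{\mathcal A}
\def\bs{\backslash}
\def\ra{\rightarrow}

\title{Cells and width of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every closed orientable hyperbolic manifold of odd dimension $n$ can be swept out by hypersurfaces of area at most a dimensional constant times its number of middle-dimensional cells. So its Morse number is bounded below, up to such a constant, by the Cheeger constant times the volume, and by $e^{(n-2)r}$ if it contains an embedded $r$-ball. We also get linear lower bounds for some higher rank locally symmetric manifolds of Euler characteristic zero.
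\end{abstract}
\maketitle

\section{introduction}

How many cells does it take to build a hyperbolic manifold $M$? Algebraically, this asks how small a free resolution over the group ring of $\Gamma=\pi_1M$ can be. In this paper we bound the size of any resolution from below by a geometric invariant of $M$, its width.

\subsection*{On counting cells}
In even dimensions the middle $L^2$-Betti number forces the number of cells to be at least proportional to the volume, and the same holds for all locally symmetric spaces with discrete series (see \cite{luck,mtw}). In odd dimensions all $L^2$-Betti numbers vanish, and volume alone gives no bound: the cyclic covers of a fibered $3$-manifold need only boundedly many cells. Gromov's question of how Morse numbers grow in finite covers (recorded in \cite{pajitnov}) is therefore of a different nature there.

Two methods have been used. The first is division in the group ring. Building on Cohn \cite{cohn} and Hog-Angeloni \cite{hogangeloni}, Avramidi \cite{avramidi} found a division algorithm for groups acting on $\HH^n$ with large displacement, and used it to show that such groups need more than two relators if their cohomological dimension exceeds two. Avramidi and Delzant \cite{ad} extended the algorithm and proved that a closed hyperbolic manifold of injectivity radius $r$ needs at least on the order of $r/\log r$ cells in each intermediate dimension.

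The second method gives much stronger bounds, but only for $3$-manifolds. A Heegaard splitting of genus $g$ can be turned into a sweepout by surfaces of area $O(g)$. From this Bachman, Cooper and White \cite{bcw} obtained $g\geq\frac12\cosh r$ whenever $M$ contains an embedded $r$-ball, and Lackenby \cite{lackenby} bounded $g$ below by a multiple of the Cheeger constant times the volume (see also the appendix to \cite{gg}). These arguments rest on the Gauss--Bonnet theorem for surfaces.

We show that the conclusion of the second method holds in all odd dimensions, and for complexes of modules. A {\it sweepout} of $M$ is an increasing family of subsets with piecewise smooth boundary, going from $\emptyset$ to $M$, whose volume varies continuously. The {\it width} of $M$ is the infimum over sweepouts of the largest boundary area. Let $C$ be a chain complex of finitely generated free $\RR\Gamma$-modules with an augmentation, that is, a chain map to the trivial module $\RR$ in degree zero. Call $C$ {\it essential} if it receives an augmentation preserving chain map from a free resolution of $\RR$. For example, $C$ could itself be a resolution.

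\begin{theorem}[Cells bound width]\label{main}
For each $n=2k+1\geq3$ there is $c_n>0$ with the following property. If $M=\Gamma\bs\HH^n$ is a closed orientable hyperbolic manifold and $C$ is an essential complex over $\RR\Gamma$, then
$$\rank C_k\geq c_n\width(M).$$
\end{theorem}

There is no assumption on the injectivity radius or on arithmeticity, and $M$ need not contain any totally geodesic hypersurface.

\subsection*{Topological application}
\begin{corollary}\label{cells}
A finite complex homotopy equivalent to $M$ has at least $c_n\width(M)$ cells in each of the dimensions $k$ and $k+1$. The same bound holds for the number of critical points of index $k$, and of index $k+1$, of any Morse function on a closed oriented $n$-manifold that maps to $M$ with non-zero degree.
\end{corollary}

\subsection*{Geometric application}
Write $m(M)$ for any one of the numbers counted in Corollary \ref{cells}, and $h(M)$ for the Cheeger constant.

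\begin{corollary}\label{geometry}
There is $c_n'>0$ such that
\begin{itemize}
\item $m(M)\geq c_n'\,h(M)\vol(M)$, and
\item $m(M)\geq c_n'\,e^{(n-2)r}$ if $M$ contains an embedded ball of radius $r$.
\end{itemize}
\end{corollary}

These are the inequalities of Lackenby and of Bachman--Cooper--White in every odd dimension. The second improves the bound $r/\log r$ of \cite{ad} in the middle dimensions, and asks for just one large ball. The first is sharp up to the constant on any family of covers with Cheeger constants bounded below, since lifting a Morse function gives a linear upper bound. By \cite{clozel,buser}, the congruence covers of any closed arithmetic hyperbolic manifold form such a family.

\subsection*{On higher rank}
Avramidi and Delzant \cite{adwaist} proposed a higher rank version of their theorem on ideals in order to count cells in other locally symmetric spaces, but Fujiwara \cite{fujiwara} found a counterexample to it. Our method does reach some of these spaces.

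Let $G$ be the group of orientation preserving isometries of $\HH^n$. Let $Y=G'/K'$ be a symmetric space of non-compact type and dimension $2l$, with $G'$ the identity component of its isometry group and $\rank G'=\rank K'$. For a lattice $\Gamma<G\times G'$, let $\lambda(\Gamma)$ be the {\it spectral gap of the first factor}. It is the largest number such that, for every $f\in L^2(\Gamma\bs(G\times G'))$ of mean zero, the average of $\|f-f(\,\cdot\,h)\|^2$ over those $h\in G$ that move a basepoint by at most $1$ is at least $\lambda(\Gamma)\|f\|^2$.

\begin{theorem}\label{higher}
There is $c>0$, depending only on $n=2k+1$ and $Y$, such that for every torsion-free uniform lattice $\Gamma<G\times G'$ and every essential complex $C$ over $\RR\Gamma$,
$$\rank C_{k+l}\geq c\,\lambda(\Gamma)\vol(\Gamma\bs(\HH^n\times Y)).$$
\end{theorem}

Clozel's theorem \cite{clozel} bounds $\lambda$ below on the congruence subgroups of an irreducible arithmetic lattice. So the Morse numbers of congruence covers of a closed irreducible quotient of $\HH^3\times\HH^2\times\dots\times\HH^2$, for instance, grow linearly in the degree, although all their $L^2$-Betti numbers are zero.

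\subsection*{On the method}
The division algorithm follows the supports of group ring elements as they shrink. We instead let a neighborhood of a hyperplane grow, and record which $L^2$-harmonic forms on the hyperplane are represented by cycles of $C$ supported in it. A count on a tree shows that the subspaces recorded by nearby hyperplanes agree, up to an error bounded by $\rank C_k$. The front along which these subspaces change from nothing to everything is the sweepout.

Several ingredients are borrowed. Cutting a free complex along a tree goes back to Waldhausen \cite{waldhausen}. The dimension theory is the usual one for measure preserving actions (see \cite{luck}). The operator $U$ below is the Beurling transform on forms \cite{im}. Turning a dimension count into an almost invariant projection is the idea behind the dimension expanders of Lubotzky and Zelmanov \cite{lz}.

The method has limits. It sees only the two middle dimensions and only characteristic zero, whereas \cite{ad} treats all intermediate dimensions, all fields and variable curvature. It says nothing about simple groups of higher rank.

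\subsection*{Plan of the paper}
Section \ref{trees} contains the count on trees, and Section \ref{forms} the facts about harmonic forms that we need. They are combined to prove Theorem \ref{main} in Section \ref{proof}. The corollaries are derived in Section \ref{applications} and Theorem \ref{higher} in Section \ref{products}.

\subsection*{Notation and terminology}
Fix $o\in\HH^n$ and let $S=S^{2k}$ be the sphere at infinity. Haar measure is normalized so that $\vol(\Gamma\bs G)=\vol M$. We write $A\lesssim B$ if $A\leq cB$ for a constant $c$ depending {\it only on $n$}. Constants written ``const'' may depend on $M$, $C$ and the other data; they serve only to justify convergence.

\subsubsection*{Cells}
Put $N=\rank C_k$ and choose bases for the modules $C_j$. A {\it cell} is a translate $\gamma\sigma$ of a basis element $\sigma$, and we think of it as located at $\gamma o$. The boundary of a $k$-cell is supported within a fixed distance $\rho$ of it, and $\partial$ is bounded on square summable chains.

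\subsubsection*{Cycles along a hyperplane}
For a hyperplane $\Pi\subset\HH^n$ and $s\geq0$, let $V_s(\Pi)$ be the space of square summable $k$-chains on the cells at distance $<s$ from $\Pi$. Let $Z_s(\Pi)\subset V_s(\Pi)$ be the subspace of cycles.

\section{\label{trees}Counting cycles on a tree}

The number $N$ enters the proof through the following observation.

\begin{lemma}\label{tree}
Take a finite tree with $m\geq1$ edges, and color its vertices alternately $0$ and $1$. Let $K_i\subset\RR^m$ consist of the functions on edges that sum to zero around every vertex of color $i$. Then $K_0\cap K_1=0$ and $\dim K_0+\dim K_1=m-1$.
\end{lemma}
\begin{proof}
The support of a non-zero function has a leaf, and the sum around that leaf is non-zero. So $K_0\cap K_1=0$. The equations defining $K_i$ involve disjoint sets of edges, and there are $m+1$ vertices in all. So the two dimensions add up to $2m-(m+1)$.
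\end{proof}

\subsection{Walls}
By Millson \cite{millson}, some closed orientable hyperbolic $n$-manifold contains an embedded two-sided totally geodesic hypersurface. Cutting along it and doubling a component, we get a closed manifold $M_0=\Gamma_0\bs\HH^n$ divided into two pieces by a totally geodesic hypersurface. We fix $M_0$ once and for all; it has nothing to do with $M$.

The lifts of the hypersurface form a locally finite family of hyperplanes at positive distance from one another, which we call {\it walls}. The complementary regions are the vertices of a tree whose edges are the walls. The two pieces of $M_0$ color the regions $0$ and $1$.

Translating by $G$ gives a colored system of walls for each point $\omega$ of $\Omega=G/\Gamma_0$. We give $\Omega$ its $G$-invariant probability measure. In this way we have a random system of walls whose law is $\Gamma$-invariant.

\subsection{Dimension}
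We will consider measurable, $\Gamma$-equivariant families of Hilbert spaces and of uniformly bounded operators indexed by $\omega\in\Omega$. Every space will be a closed subspace of either the $\ell^2$-space on pairs (cell, wall) or the $L^2$-forms on the union of the walls. Let $\chi$ be multiplication by the indicator function of a bounded fundamental domain for $\Gamma$ that contains $o$, and put
$$\|A\|_2^2=\int_\Omega\|A_\omega\chi\|_{HS}^2\,d\omega,\qquad\dim W=\|\text{projection onto }W\|_2^2.$$
Here $HS$ denotes the Hilbert--Schmidt norm. Inserting $1=\sum_\gamma\gamma\chi\gamma^{-1}$ and using invariance of the measure shows $\|A\|_2=\|A^*\|_2$. So $\|A\|_2^2=\tr(A^*A)$ for a trace $\tr$, and the polar decomposition gives
\begin{equation}\label{ranknullity}
\dim W=\dim\ker A+\dim\overline{AW}
\end{equation}
for an operator $A$ defined on $W$. In particular, if $W\cap W'=0$ then $\overline{W+W'}$ has dimension $\dim W+\dim W'$.

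\subsection{The count}
Taking Hilbert sums over the walls of $\omega$, put
$$V_s=\bigoplus_\Pi V_s(\Pi),\qquad Z_s=\bigoplus_\Pi Z_s(\Pi).$$
Then $\dim V_s$ is $N$ times the expected number of walls at distance $<s$ from $o$. It is finite and continuous in $s$.

Let $K_i\subset V_s$ consist of the families $(z_\Pi)$ such that, for each region $v$ of color $i$,
$$\sum_{\Pi\subset\partial v}z_\Pi=0.$$
The coefficient of each cell in this sum is a finite sum.

\begin{proposition}\label{count}
For any equivariant operator $\phi$ defined on $Z_s$,
$$\dim\overline{\phi(Z_s)}-\dim\overline{\phi(Z_s\cap K_0)}-\dim\overline{\phi(Z_s\cap K_1)}\leq N.$$
\end{proposition}
\begin{proof}
For an equivariant closed subspace $W\subset V_s$ put
$$\delta(W)=\dim W-\dim(W\cap K_0)-\dim(W\cap K_1).$$
The walls at distance $<s$ from a given cell are those that meet an open ball, so they are the edges of a finite subtree. The spaces $V_s,K_0,K_1$ split as sums over cells, and Lemma \ref{tree} applies to each non-zero summand. Therefore $K_0\cap K_1=0$ and $\delta(V_s)\leq N$. In particular $\delta(W)\geq0$ for every $W$.

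The boundary operator maps $V_s$ to the analogous space of $(k-1)$-chains with radius $s+\rho$, and takes $K_0,K_1$ into the analogous subspaces there. Those also meet trivially, so
$$\dim\overline{\partial K_0}+\dim\overline{\partial K_1}\leq\dim\overline{\partial V_s}.$$
By (\ref{ranknullity}) this says $\delta(Z_s)\leq\delta(V_s)\leq N$. Using (\ref{ranknullity}) once more, the quantity in the proposition equals $\delta(Z_s)-\delta(\ker\phi)$, which is at most $N$.
\end{proof}

\section{\label{forms}Harmonic forms on hyperplanes}

On a $2k$-manifold, the $L^2$-norm and the Hodge star on $k$-forms are conformally invariant. Let $\cH(\Pi)$ be the space of closed and coclosed $L^2$ $k$-forms on a hyperplane $\Pi$, and define $\cH(D)$ in the same way for a round ball $D\subset S$.

The boundary of $\Pi$ divides $S$ into two balls $D$ and $D^*$. Following normal geodesics gives conformal maps from $\Pi$ to each of them, and we use these to identify
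$$\cH(D)=\cH(\Pi)=\cH(D^*).$$
The resulting map between $\cH(D)$ and $\cH(D^*)$ is pullback by the reflection $\iota$ in $\partial D$. We extend forms on balls by zero to all of $S$.

\subsection{The model ball}
Let $\BB\subset\RR^{2k}\subset S$ be the unit ball and $\cH=\cH(\BB)$. The coefficients of a form in $\cH$ are harmonic functions. Expanding them gives an orthogonal decomposition $\cH=\bigoplus_{m\geq0}\cH^m$, where $\cH^m$ consists of the closed and coclosed forms whose coefficients are homogeneous polynomials of degree $m$. Let $F=\cH^0$ be the constant forms, $b=\dim F=\binom{2k}{k}$, and $e$ the orthogonal projection onto $F$.

Choose two walls of a region of color $0$. After conjugating $\Gamma_0$, we may assume that their boundaries are $\partial\BB$ and $\partial(a\BB)$, where $a\in G$ is the dilation by a factor $\theta<1$. The number $\theta$ depends only on $n$. Let
$$R:\cH\ra\cH$$
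be restriction to $a\BB$ followed by pullback by $a$. It acts on $\cH^m$ as multiplication by $\theta^{k+m}$. So $R$ is a self-adjoint contraction whose top eigenspace is $F$.

\subsection{The Beurling transform}
Since $H^k(S)=0$, the $L^2$ $k$-forms on $S$ are the orthogonal sum of the closed and the coclosed ones, and the smooth exact forms are dense in the first summand. Let $U$ be the involution that is $-1$ on closed forms and $+1$ on coclosed forms.

\begin{lemma}[Reflection]\label{reflection}
If $f\in\cH(D)$, then $Uf=-\iota^*f\in\cH(D^*)$.
\end{lemma}
\begin{proof}
We may assume that $D=\BB$ and, by density, that $f$ is polynomial. The forms $f$ and $\iota^*f$ have the same pullback to $\partial D$, so $f+\iota^*f$ is weakly closed by Stokes' theorem. The same applies to $*f$. Since $\iota^*$ anticommutes with $*$, it follows that $f-\iota^*f$ is coclosed. Now write $2f$ as the sum of these two forms.
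\end{proof}

\subsection{The class of a cycle}
The compactly supported smooth forms $\cA_j=\Omega_c^{n-j}(\HH^n)$, augmented by integration, are a resolution of $\RR$. Since $C$ is free, there is an equivariant, augmentation preserving chain map $\psi:C\ra\cA$.

For $z\in Z_s(\Pi)$, the locally finite sum $\psi(z)$ is a smooth closed $(k+1)$-form. It is supported in a neighborhood $\mathcal N_\Pi$ of $\Pi$ whose radius does not depend on $z$ or $\Pi$, and its $L^2$-norm is at most $\mathrm{const}\,\|z\|$. Let $\pi:\HH^n\ra\Pi$ be the nearest point projection. Pullback by $\pi$ is bounded from $L^2(\Pi)$ to $L^2(\mathcal N_\Pi)$. So we can define a bounded operator $\phi_\Pi:Z_s(\Pi)\ra\cH(\Pi)$ by
$$\langle\phi_\Pi(z),f\rangle=\int_{\HH^n}\psi(z)\wedge\pi^*f\qquad\text{for all }f\in\cH(\Pi).$$
Let $P_{s,\Pi}$ be the orthogonal projection of $\cH(\Pi)$ onto the closure of $\phi_\Pi(Z_s(\Pi))$. These projections increase with $s$, vanish for $s=0$, and depend measurably and $\Gamma$-equivariantly on $\Pi$. Note that they are defined for {\it every} hyperplane, without reference to the walls.

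Below we use Gaffney's form of Stokes' theorem \cite{gaffney}: on a complete manifold, $\int d\zeta=0$ whenever $\zeta$ and $d\zeta$ are both integrable.

\begin{lemma}[Cancellation]\label{cancel}
Let $v$ be a region of a system of walls. For $\Pi\subset\partial v$, let $D_\Pi\subset S$ be the ball on the far side of $\Pi$. Suppose that $z_\Pi\in Z_s(\Pi)$ satisfy $\sum\|z_\Pi\|^2<\infty$ and $\sum z_\Pi=0$. Then the form on $S$ that equals $\phi_\Pi(z_\Pi)$ on each $D_\Pi$, and is zero elsewhere, is coclosed.
\end{lemma}
\begin{proof}
The balls $D_\Pi$ are disjoint, so the form is in $L^2$. We must show that it is orthogonal to every smooth exact form on $S$. Extend such a form to a smooth exact form $\alpha$ on the closed ball $\HH^n\cup S$. In the hyperbolic metric,
\begin{equation}\label{decay}
|\alpha|(x)\leq\mathrm{const}\cdot e^{-kd(o,x)}.
\end{equation}
We claim that, for each wall $\Pi$ with $D=D_\Pi$, and each $z\in Z_s(\Pi)$,
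\begin{equation}\label{pairing}
\int\psi(z)\wedge\alpha=\langle\phi_\Pi(z),\alpha|_D\rangle.
\end{equation}

Use Fermi coordinates $(y,t)\in\Pi\times\RR$, with $t\ra+\infty$ towards $D$. The metric is $\cosh^2t\,g_\Pi+dt^2$, and $d(o,(y,t))\geq d(o,y)+|t|-\mathrm{const}$. Write $\alpha=\alpha_t+dt\wedge\alpha_t'$, where $\alpha_t$ and $\alpha_t'$ are forms on $\Pi$. As $t\ra\infty$, the form $\alpha_t$ tends to the closed $L^2$-form $\beta$ that corresponds to $\alpha|_D$. By (\ref{decay}), the norm of the $(k-1)$-form $\alpha'_t$ in the metric $g_\Pi$ is at most $\mathrm{const}\cdot e^{-|t|}e^{-kd(o,y)}$. Since volume in $\Pi$ grows at the exponential rate $2k-1$, the form
$$\xi=-\int_t^\infty\alpha'_\tau\,d\tau$$
lies in $L^2(\mathcal N_\Pi)$, and so does $d\xi=\alpha-\pi^*\beta$. By Stokes' theorem we may replace $\alpha$ by $\pi^*\beta$ on the left of (\ref{pairing}). Next, $\beta$ differs from its harmonic part $f$ by an $L^2$-limit of differentials of compactly supported forms on $\Pi$. So we may replace $\pi^*\beta$ by $\pi^*f$. The integral then equals $\langle\phi_\Pi(z),f\rangle=\langle\phi_\Pi(z),\beta\rangle$, which proves the claim.

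It remains to sum over the walls. From (\ref{decay}) and the hyperbolic Pythagorean theorem we get, with constants independent of $\Pi$,
$$\|\alpha\|^2_{L^2(\mathcal N_\Pi)}\leq\mathrm{const}\cdot e^{-2kd(o,\Pi)}\leq\mathrm{const}\cdot\vol(D_\Pi).$$
These numbers are summable because the balls are disjoint. So, by Cauchy--Schwarz, the double sum
$$\sum_\Pi\sum_\sigma z_\Pi(\sigma)\int\psi(\sigma)\wedge\alpha$$
over walls and cells converges absolutely. Summing over $\Pi$ first gives zero. Summing over $\sigma$ first gives the inner product of our form with $\alpha|_S$, by (\ref{pairing}).
\end{proof}

The next lemma is the only place where we use that $C$ is essential.

\begin{lemma}[Saturation]\label{saturate}
If $s$ is large enough, then $P_{s,\Pi}=1$ for all $\Pi$.
\end{lemma}
\begin{proof}
Lift a smooth triangulation of $M$ to $\HH^n$, and let $T_j$ be the finitely supported simplicial $(n-j)$-cochains. Then $T$ is a free resolution of $\RR$, so there is an augmentation preserving chain map $T\ra C$. Precomposing with integration over simplices gives an equivariant chain map $I:\cA\ra C$.

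Call a linear map between the spaces $\cA_j$ {\it tame} if, on the forms supported in any given compact set, it is $C^\infty$-continuous and takes values in the forms supported in some other compact set. We claim that $\psi I$ is chain homotopic to the identity by a tame equivariant homotopy $\Psi$. Indeed, the augmented complex $\cA$ has a tame contraction, by the Poincar\'e lemma with compact supports \cite[\S4]{bt}. Choose a compactly supported smooth function $\kappa$ whose $\Gamma$-translates sum to $1$. If $L$ is tame and $dL$ is equivariant, then
$$\overline L(u)=\sum_\gamma\gamma L(\kappa\cdot\gamma^{-1}u)$$
is tame and equivariant, and $d\overline L=dL$. So the usual inductive construction of a chain homotopy goes through.

By equivariance, $I$ and $\Psi$ move supports a bounded distance and are locally bounded in terms of finitely many derivatives. So they extend to forms $u$ whose $C^r$-norms on the translates of a fundamental domain are square summable for every $r$. For such $u$, the chain $Iu$ is square summable and $\Psi u$ is in $L^2$.

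Given $f\in\cH(\Pi)$, take $u=\eta(t)\,dt\wedge\pi^*(*f)$, where $\eta$ is a bump function on $[-1,1]$ with integral $1$. This form is closed, and it has the required summability by elliptic estimates for $f$. Then $z=Iu$ lies in $Z_s(\Pi)$ for some $s$ independent of $\Pi$ and $f$, and $\psi(z)-u=d\Psi u$. By Stokes' theorem,
$$\langle\phi_\Pi(z),f'\rangle=\int u\wedge\pi^*f'=\pm\langle f,f'\rangle$$
for all $f'\in\cH(\Pi)$. So $\phi_\Pi(z)=\pm f$.
\end{proof}

In particular, $N\geq1$.

\section{\label{proof}Proof of Theorem \ref{main}}

\subsection{Setup}
We move all the projections to the model ball. For $g\in G$, let $\Pi$ be the hyperplane bounded by $\partial(g\BB)$, regard $P_{s,\Pi}$ as acting on $\cH(g\BB)$, and put
$$P_s(g)=g^{-1}P_{s,\Pi}\,g:\cH\ra\cH.$$
This is a function on $\Gamma\bs G$. If $h$ lies in the stabilizer $H\cong\mathrm{SO}_0(n-1,1)$ of $\BB$, then
\begin{equation}\label{equivariance}
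P_s(g)h=hP_s(gh).
\end{equation}
For an operator valued function $A$ on $\Gamma\bs G$ we write $\|A\|^2=\int\|A(g)\|^2_{HS}\,dg$. We drop $s$ from the notation while it is fixed.

\subsection{Nearby hyperplanes almost agree}
\begin{proposition}\label{energy}
The function $\Delta(g)=RP(g)-P(ga)R$ satisfies
$$\|\Delta\|^2\leq8\vol(M_0)\,N.$$
\end{proposition}
\begin{proof}
Summing over the walls of $\omega$, put
$$E=\bigoplus_\Pi\cH(\Pi),\qquad\mathbf P=\bigoplus_\Pi P_{s,\Pi},\qquad\phi=\bigoplus_\Pi\phi_\Pi,\qquad E_s=\mathbf PE=\overline{\phi(Z_s)}.$$
The dimension of $E$ is finite, since the reproducing kernel of $\cH(\Pi)$ has constant finite trace along the diagonal.

For a region $v$, the identifications $\cH(\Pi)=\cH(D_\Pi)$ give an isometric embedding $J_v$ of $\bigoplus_{\Pi\subset\partial v}\cH(\Pi)$ into the $L^2$ $k$-forms on $S$. Each wall bounds exactly one region of each color. So for $i=0,1$ we get a self-adjoint contraction of $E$,
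$$U_i=\bigoplus_{v\text{ of color }i}J_v^*UJ_v.$$
It has two properties.
\begin{itemize}
\item It is the identity on $L_i=\overline{\phi(Z_s\cap K_i)}\subset E_s$, by Lemma \ref{cancel}.
\item Its diagonal blocks $\cH(\Pi)\ra\cH(\Pi)$ vanish, by Lemma \ref{reflection}.
\end{itemize}
Let $B_i=\mathbf PU_i\mathbf P$. Since $\mathbf P$ is block diagonal, the second property gives $\tr B_i=0$. By the first, $\frac12(\mathbf P+B_i)$ is the identity on $L_i$. Also $\|B_i\|_2^2+\|(1-\mathbf P)U_i\mathbf P\|_2^2=\|U_i\mathbf P\|_2^2\leq\dim E_s$. Therefore
$$\dim L_i\leq\tfrac14\|\mathbf P+B_i\|_2^2=\tfrac14\dim E_s+\tfrac14\|B_i\|_2^2\leq\tfrac12\dim E_s-\tfrac14\|(1-\mathbf P)U_i\mathbf P\|_2^2.$$
On the other hand, $\dim L_0+\dim L_1\geq\dim E_s-N$ by Proposition \ref{count}. Comparing the two, we find
\begin{equation}\label{commutator}
\|[U_0,\mathbf P]\|_2^2=2\|(1-\mathbf P)U_0\mathbf P\|_2^2\leq8N.
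\end{equation}

The left side is the expected value of a sum over ordered pairs of walls. For $\omega=g\Gamma_0$, we keep only the pairs obtained from our two chosen walls by applying $g\gamma_0$ with $\gamma_0\in\Gamma_0$. These are distinct, because an element preserving both walls fixes their common perpendicular and $\Gamma_0$ acts freely.

Consider the pair given by $g$. The balls on the far sides of its two walls are $g\BB^*$ and $ga\BB$. By Lemma \ref{reflection}, the corresponding block of $U_0$ is minus the restriction map $\cH(g\BB)\ra\cH(ga\BB)$. So the corresponding block $\Delta_g$ of $[U_0,\mathbf P]$ is unitarily equivalent to $-\Delta(g)$. Unfolding first over $\Gamma_0$ and then over $\Gamma$,
\begin{align*}
\vol(M_0)\,\|[U_0,\mathbf P]\|_2^2&\geq\int_G\|\Delta_g\chi\|_{HS}^2\,dg\\
&=\int_{\Gamma\bs G}\sum_{\gamma\in\Gamma}\|\Delta_g\gamma^{-1}\chi\gamma\|^2_{HS}\,dg=\|\Delta\|^2.\qedhere
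\end{align*}
\end{proof}

\subsection{From projections to a function}
We compress to the constant forms. Put
$$p_s(g)=eP_s(g)e,\qquad t_s(g)=\Tr p_s(g)\in[0,b].$$

\begin{proposition}\label{density}
The functions $t_s$ increase with $s$ from the constant $0$ to the constant $b$, continuously in $L^1(\Gamma\bs G)$. Moreover, for every $s$,
\begin{enumerate}
\item $\int\Tr(p-p^2)\,dg\lesssim N$, and
\item $\|t-t(\,\cdot\,h)\|^2\lesssim N$ for all $h\in G$ with $d(o,ho)\leq8$.
\end{enumerate}
\end{proposition}
\begin{proof}
Monotonicity is clear, and the final value $b$ is reached by Lemma \ref{saturate}. Evaluation at the center of $\BB$ kills $F^\perp$ and is a multiple of an isometry on $F$. So $t_s(g)$ is a fixed multiple of the trace of the kernel of $P_s(g)$ at the center. Averaging the volume measure of the walls over $\Omega$ gives a $G$-invariant measure on pointed hyperplanes. Hence $\dim E_s$ is a fixed positive multiple of $\int t_s$. For $s<s'$ we have $Z_{s'}\cap V_s=Z_s$, so
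$$\dim E_{s'}-\dim E_s\leq\dim Z_{s'}-\dim Z_s\leq\dim V_{s'}-\dim V_s.$$
Since $\dim V_s$ is continuous, this proves continuity in $L^1$.

Next, $[R^2,P]=R\Delta-\Delta^*R$ and
$$(1-e)[R^2,P]e=(R^2-\theta^{2k})(1-e)Pe.$$
On $F^\perp$ we have $0\leq R^2\leq\theta^{2k+2}$. So Proposition \ref{energy} gives
\begin{equation}\label{offdiagonal}
\|(1-e)Pe\|^2\lesssim N.
\end{equation}
This is the first assertion, because $p-p^2=eP(1-e)Pe$.

We check the second assertion on generators. For $h=a$ it follows from
$$e\Delta(g)e=\theta^k(p(g)-p(ga)).$$
Let $H_1$ be a compact symmetric neighborhood of the identity in $H$ on which $T_h=ehe$ is invertible as an operator on $F$. For $h\in H_1$, compressing (\ref{equivariance}) to $F$ gives
$$p(g)T_h-T_hp(gh)=eh(1-e)P(gh)e-eP(g)(1-e)he.$$
Multiply by $T_h^{-1}$, take traces and use (\ref{offdiagonal}). This proves the assertion for $h\in H_1$, uniformly.

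The set $\Sigma=H_1\cup\{a^{\pm1}\}$ generates $G$. Indeed, the group it generates contains the distinct connected subgroups $H$ and $aHa^{-1}$, and $\mathfrak{so}(n-1,1)$ is a maximal subalgebra of $\mathfrak{so}(n,1)$. By Baire's theorem some power of $\Sigma$ has interior, so the compact set $\{h\mid d(o,ho)\leq8\}$ lies in a power of $\Sigma$ that depends only on $n$. The second assertion now follows from the triangle inequality.
\end{proof}

Let $u_s=\min(t_s,1)$. Since $\Tr p^2\leq t^2$, we have $u(1-u)\leq\Tr(p-p^2)$. Combine Proposition \ref{density} with the identity
$$u(1-u')+u'(1-u)=(u-u')^2+u(1-u)+u'(1-u').$$
We conclude that, for every $s$ and every $h$ with $d(o,ho)\leq8$,
\begin{equation}\label{front}
\int_{\Gamma\bs G}u_s(g)\,(1-u_s(gh))\,dg\lesssim N.
\end{equation}
Informally, $u_s$ is close to the indicator function of a set whose boundary has size $\lesssim N$.

\subsection{From the function to a sweepout}
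For $x\in M$ with a lift $\tilde x$, let $\bar u_s(x)$ be the average of $u_s$ over $\{g\in G\mid d(go,\tilde x)\leq1\}$. As $s$ grows, this increases continuously from $0$ to $1$.

Choose a maximal $1$-separated set $x_1,\dots,x_q$ in $M$, with Voronoi cells $Q_1,\dots,Q_q$. Let $s_i$ be the first time at which $\bar u_s(x_i)=\frac12$, and number the points so that $s_1\leq\dots\leq s_q$. We will sweep out $M$ by adding the cells in this order.

Fix $j$, and put $s=s_j$ and $A_j=Q_1\cup\dots\cup Q_j$. Then $\bar u_s(x_i)\geq\frac12$ for $i\leq j$ and $\bar u_s(x_i)\leq\frac12$ for $i>j$. Call $Q_i$ a {\it frontier cell} if $i\leq j$ and it touches some $Q_{i'}$ with $i'>j$.

Suppose $go$ lies over a point of such a cell. Then the $4$-ball about $go$ contains the unit balls about some lifts of $x_i$ and $x_{i'}$. With $B_4=\{h\in G\mid d(o,ho)\leq4\}$, this gives
$$1\lesssim\int_{B_4}\int_{B_4}u_s(gh)(1-u_s(gh'))\,dh\,dh'.$$
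Integrating over $g$ and using (\ref{front}) for $h^{-1}h'$, we see that the frontier cells have total volume $\lesssim N$.

Each $Q_i$ is the image of the Voronoi cell $\tilde Q_i$ of a lift $\tilde x_i$, taken with respect to all lifts of all the points. This is a convex polyhedron in the unit ball about $\tilde x_i$, and its interior embeds in $M$. Its faces that separate $Q_i$ from other cells lie in hyperplanes at distance at least $\frac12$ from $\tilde x_i$. Coning these faces to $\tilde x_i$ shows that their total area is $\lesssim\vol Q_i$. Therefore $\partial A_j$ has area $\lesssim N$.

To pass from $A_j$ to $A_{j+1}$, add the images of $\tilde Q_{j+1}\cap B(\tilde x_{j+1},r)$ for $0\leq r\leq1$. By convexity, the boundaries of these sets have area at most that of a unit sphere. So we have a sweepout with all boundary areas $\lesssim N+1\leq2N$. This finishes the proof of Theorem \ref{main}. \qed

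\section{\label{applications}Topological and geometric applications}

\subsection{Proof of Corollary \ref{cells}}
For a finite complex homotopy equivalent to $M$, the cellular chain complex $C$ of the universal cover is a free resolution. This handles the $k$-cells. By Poincar\'e duality, the dual complex $C^{n-*}$ is chain homotopy equivalent to $C$, so it is essential. Its rank in degree $k$ is the number of $(k+1)$-cells.

Now let $f:X\ra M$ have non-zero degree. A Morse function on $X$ gives a homotopy equivalent complex with one cell for each critical point. Let $C$ be the chain complex of the $\Gamma$-cover induced by $f$. Poincar\'e duality on $M$ and on $X$ gives an equivariant transfer $f^!:C_*(\HH^n)\ra C$ such that $f_*f^!$ is chain homotopic to multiplication by $\deg f$. So $f^!/\deg f$ preserves augmentations and $C$ is essential. This handles index $k$. For index $k+1$, change the sign of the Morse function. \qed

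\subsection{Proof of Corollary \ref{geometry}}
Every sweepout contains a set with half the volume of $M$. So $\width(M)\geq\frac12h(M)\vol(M)$, which gives the first bullet.

For the second we may assume $r\geq2$, since $m(M)\geq1$. The shell between radii $r-1$ and $r$ in the embedded ball is uniformly bi-Lipschitz to the product of a unit interval and a round $(n-1)$-sphere of radius $e^r$. Its volume is $\gtrsim e^{(n-1)r}$, and the $L^1$-Poincar\'e inequalities on the two factors show that its Cheeger constant is $\gtrsim e^{-r}$. Every sweepout of $M$ bisects the shell at some time, so $\width(M)\gtrsim e^{(n-2)r}$. \qed

\section{\label{products}Higher rank}

We now prove Theorem \ref{higher}. Put $M=\Gamma\bs(\HH^n\times Y)$ and $N=\rank C_{k+l}$. Constants implicit in $\lesssim$ may now also depend on $Y$. By Borel \cite{borel}, the $L^2$-harmonic $l$-forms on $Y$ are a non-zero finite sum of irreducible representations of $G'$. Fix one real irreducible summand $\cK$.

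\subsection{Carrying along the second factor}
Replace each hyperplane $\Pi$ by $\Pi\times Y$, chains of degree $k$ by chains of degree $k+l$, and $\cH(\Pi)$ by $\cH(\Pi)\otimes\cK$. Cells and the fundamental domain now lie in $\HH^n\times Y$, and $\Gamma$ acts on $\Omega$ through its projection to $G$. The walls near a cell still form a finite tree, so Section \ref{trees} is unchanged.

In Section \ref{forms}, let $\cA$ be the compactly supported forms on $\HH^n\times Y$, and define $\phi_\Pi$ by pairing $\psi(z)$ with $\pi^*f\wedge\nu$ for $\nu\in\cK$. In the proof of Lemma \ref{cancel}, wedge $\alpha$, $\xi$ and $\pi^*\beta$ with $\nu$. Since $\nu$ is closed and in $L^2$, the same estimates and applications of Stokes' theorem are valid, and they show that the resulting form is fixed by $U\otimes1$. In the proof of Lemma \ref{saturate}, wedge $u$ with $*\nu$ to get a cycle with class $\pm f\otimes\nu$. With $U\otimes1$ in place of $U$, we obtain (\ref{commutator}) exactly as before.

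The operators $P(g)$, for $g\in G$, now act on $\cH\otimes\cK$. Instead of being $\Gamma$-invariant, they satisfy
\begin{equation}\label{field}
A(\gamma g)=\gamma'A(g)\gamma'^{-1}\qquad\text{for }(\gamma,\gamma')\in\Gamma.
\end{equation}
Let $\epsilon:\Lambda^lT^*_yY\ra\cK$ be the adjoint of evaluation at the basepoint $y\in Y$. For a family $A$ satisfying (\ref{field}), the function
$$\widehat A(g,g')=g'^{-1}A(g)g'\circ(1\otimes\epsilon)$$
is $\Gamma$-invariant, and we put
$$\|A\|^2=\int_{\Gamma\bs(G\times G')}\|\widehat A\|_{HS}^2.$$
This is the integral, over a fundamental domain for $\Gamma$ in $G\times\BB\times Y$, of the pointwise trace of the kernel of $A^*A$. As in Section \ref{trees}, we have $\|A\|=\|A^*\|$, so $\|A\|^2=\tau(A^*A)$ for a trace $\tau$. The same description shows that unfolding (\ref{commutator}) again gives $\|\Delta\|^2\lesssim N$. We use the same notation for families of operators on $\cK$ alone. There $\tau(1)$ is a fixed positive multiple of $\vol M$.

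Let $p=ePe$, acting on $F\otimes\cK$, and let $t=\Tr_Fp$ be its partial trace, acting on $\cK$. The partial trace is invariant under conjugation by $\mathrm{GL}(F)$, so the computations in the proof of Proposition \ref{density} apply verbatim. They show that $\tau(t_s)$ increases continuously from $0$ to $b\,\tau(1)$, and that
\begin{equation}\label{operatorversion}
\tau(p-p^2)\lesssim N,\qquad\|t-t(\,\cdot\,h)\|^2\lesssim N\quad\text{for }h\in G\text{ with }d(o,ho)\leq8.
\end{equation}

\subsection{Using the spectral gap}
Write $\lambda=\lambda(\Gamma)$, which we may assume is positive. Note that $\lambda\leq4$. Choose $s$ so that $\tau(t)=\mu\,\tau(1)$ with $\mu=1/(2b^2)$.

The mean of $g'^{-1}t(g)g'$ over $\Gamma\bs(G\times G')$ is a self-adjoint operator that commutes with $G'$. Since $\cK$ is irreducible, it is a scalar, and taking traces shows that it equals $\mu$. So $\widehat t$ has mean $\mu\epsilon$. Apply the spectral gap to each coordinate of the Hilbert space valued function $\widehat t-\mu\epsilon$. By (\ref{operatorversion}),
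$$\|t-\mu\|^2\lesssim N/\lambda.$$

Let $e_1,\dots,e_b$ be the projections onto the vectors of an orthonormal basis of $F$. The diagonal entries $e_ipe_i$, viewed as operators on $\cK$, lie between $0$ and $t$. So
$$\|p\|\leq\sum_i\|p^{1/2}e_ip^{1/2}\|=\sum_i\|e_ipe_i\|\leq b\,\|t\|.$$
Putting everything together,
$$\mu\,\tau(1)=\tau(p)=\|p\|^2+\tau(p-p^2)\leq b^2\mu^2\tau(1)+b^2\|t-\mu\|^2+\tau(p-p^2).$$
The first term on the right is half of the left side, and the other two are $\lesssim N/\lambda$. Therefore $\lambda\vol M\lesssim N$, which proves Theorem \ref{higher}. \qed

\begin{remark}
The proof of Corollary \ref{cells} applies here too. It gives the same lower bound for cells and critical points in dimensions $k+l$ and $k+l+1$.
\end{remark}

\end{document}
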